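# The global Torelli theorem for Brieskorn lattices of plane curve singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1993 Hertling conjectured that an isolated hypersurface singularity is determined up to right equivalence by its Brieskorn lattice, Milnor lattice and Seifert form. We prove this conjecture, in its stronger marked form, for all plane curve singularities, and hence for all singularities of corank at most two. In every dimension and corank, we prove that these data determine the singularity up to finitely many possibilities.

## 1. Introduction

A *singularity* is a holomorphic germ $f:(\mathbb C^n,0)\to(\mathbb C,0)$ with an isolated critical point at $0$. Let $J_f$ be its Jacobian ideal and $\mu$ its Milnor number. The Milnor lattice $Ml(f)\cong\mathbb Z^\mu$ is the reduced middle homology of the Milnor fibre over a small $t>0$. It carries the Seifert form $L_f$, which determines the monodromy.

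For $a\in Ml(f)$ and a germ $\omega$ of a holomorphic $n$-form, put
$$I_f(a,\omega)(t)=\int_{a(t)}\frac{\omega}{df}.$$
The *Brieskorn lattice* $H''_f$ is the set of all functionals $I_f(\,\cdot\,,\omega)$. Write $\mathcal B(f)=(Ml(f),L_f,H''_f)$. An *isomorphism* $\mathcal B(f)\to\mathcal B(g)$ is an isometry $\rho:(Ml(f),L_f)\to(Ml(g),L_g)$ such that $\rho^*H''_g=H''_f$.

Hertling [He99] constructed a classifying space $D_{BL}$ for Brieskorn lattices. Hertling and Sevenheck [HS] studied its curvature as a tool for understanding period maps. Fix a singularity $f_0$ and its $\mu$-homotopy class, that is, all singularities joined to $f_0$ by $\mu$-constant families. The period maps of this class are
$$BL:M_\mu^{mar}\to D_{BL},\qquad LBL:M_\mu\to D_{BL}/G_{\mathbb Z}.$$
Here $M_\mu$ is the moduli space of right equivalence classes and $G_{\mathbb Z}=\operatorname{Aut}(Ml(f_0),L_{f_0})$. The space $M_\mu^{mar}$ classifies singularities $f$ together with an isometry $Ml(f)\to Ml(f_0)$ up to sign [He11].

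**Global Torelli conjecture** ([He93], [He11, Conjecture 5.3]; see [GaH2, Conjecture 1.1]). *The maps $LBL$ and $BL$ are injective.*

### Previous results

- M. Saito [Sa91] proved a local Torelli theorem. Hertling proved that $BL$ is always an immersion [He02, Theorem 12.8].
- The conjecture holds for modality at most two. Hertling and Gauss–Hertling proved this family by family, using Arnold's normal forms [He93, He11, GaH1, GaH2].
- Hertling proved it for some semiquasihomogeneous classes, including Brieskorn–Pham singularities with pairwise coprime exponents. He also proved generic injectivity of $LBL$ for semiquasihomogeneous classes whose weights satisfy $n/2-\sum w_i\ge4$. See [He11, Theorem 5.6].

### New results

**Theorem A.** *Let $f,g:(\mathbb C^2,0)\to(\mathbb C,0)$ be singularities, and let $\rho:\mathcal B(f)\to\mathcal B(g)$ be an isomorphism. Then there is a biholomorphic germ $\varphi$ of $(\mathbb C^2,0)$ with $f=g\circ\varphi$ and $\rho=\pm\varphi_*$.*

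There is no assumption on modality, number of branches or nondegeneracy. We do not even assume that $f$ and $g$ have the same topological type, which the Seifert form alone does not determine [DM].

**Corollary.** *Both $BL$ and $LBL$ are injective for the $\mu$-homotopy class of every singularity of corank at most two, in any number $n\ge2$ of variables.*

We do not prove injectivity in corank three or more. There we prove the conjecture up to finite ambiguity.

**Theorem B.** *Let $f$ be a singularity in $n\ge2$ variables. Up to right equivalence, only finitely many singularities $g$ in $n$ variables satisfy $\mathcal B(g)\cong\mathcal B(f)$. All fibres of $BL$ and $LBL$ are finite.*

### The method

We construct the graph of $\varphi$ inside the threefold $\{f(x)=g(y)\}\subset\mathbb C^4$. The isometry $\rho$ gives an integral cohomology class on the punctured threefold. Because $\rho$ respects Brieskorn lattices, this is the Chern class of a line bundle. The line bundle gives a matrix factorization of $f(x)-g(y)$, whose endomorphism algebra has dimension exactly $\mu$ because $\rho$ respects Seifert forms. This forces the matrices to have size $2\times2$, and two linear combinations of their entries cut out the graph.

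The use of the exponential sequence on a punctured singularity goes back to Mumford [Mu]. Combining the rigidity of rank one reflexive modules with Hochster's theta pairing is an idea from Dao's work on local Picard groups [Dao]. The main external input is the index theorem of Buchweitz and van Straten [BvS].

## 2. Notation and quoted results

### 2.1. Thom–Sebastiani

Let $f(x)$ and $h(y)$ be singularities in separate variables. The join of cycles gives an isomorphism $Ml(f)\otimes Ml(h)\cong Ml(f+h)$, natural under coordinate changes in $x$ and in $y$. Under it,
$$L_{f+h}=\pm L_f\otimes L_h,$$
$$I_{f+h}(a\otimes b,\omega\wedge\omega')(t)=\pm\int_0^t I_f(a,\omega)(s)\,I_h(b,\omega')(t-s)\,ds. \tag{1}$$
The signs depend only on the numbers of variables [AGV, §2.7, §13.3].

Transport along a half circle in the $t$-plane identifies $Ml(f)$ with $Ml(-f)$. It preserves Seifert forms and continues periods analytically. So isomorphisms $\mathcal B(f)\to\mathcal B(g)$ correspond to isomorphisms $\mathcal B(-f)\to\mathcal B(-g)$, with $\varphi_*$ corresponding to $\varphi_*$. We use the same letter for both.

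### 2.2. Invariant cycles in four variables

Let $\mathcal O=\mathbb C\{z_1,\dots,z_4\}$, with maximal ideal $\mathfrak m$. Let $W\in\mathcal O$ be a singularity and put $R=\mathcal O/(W)$. This ring is normal, so $W$ is irreducible.

Let $B$ be an open Milnor ball, which we shrink whenever necessary, and let $S\subset B$ be a smaller sphere. Put
$$B^*=B\setminus\{0\},\qquad U=W^{-1}(0)\cap B^*,\qquad K_t=W^{-1}(t)\cap S.$$
For small $|t|$ the $K_t$ form a trivial bundle of closed oriented $5$-manifolds, and $U$ retracts onto $K_0$.

The inclusion of the boundary of the Milnor fibre identifies $H_3(K_0,\mathbb Z)$ with the monodromy invariant sublattice $\Gamma(W)\subset Ml(W)$. On this sublattice, $L_W$ is the linking form in $S$, up to sign.

For $\gamma\in\Gamma(W)$, let $c(\gamma)\in H^2(U,\mathbb Z)$ be its Poincaré dual. If a closed $2$-form $\eta$ on a neighbourhood of $U$ represents $c(\gamma)$, then
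$$I_W(\gamma,\omega)(t)=\int_{K_t}\eta\wedge\frac{\omega}{dW}. \tag{2}$$
This period is holomorphic at $t=0$, because the cycles $\gamma(t)\subset K_t$ stay away from the critical point. Define
$$\lambda_\gamma:\mathcal O\to\mathbb C,\qquad \lambda_\gamma(h)=\frac{d}{dt}\Big|_{t=0}I_W(\gamma,h\,dz),$$
where $dz=dz_1\wedge\dots\wedge dz_4$. We say that $\gamma$ is *of Hodge type* if $I_W(\gamma,z^\nu dz)(0)=0$ for every monomial $z^\nu$.

### 2.3. Matrix factorizations

A *matrix factorization* of $W$ of size $r$ is a pair $E=(\Phi,\Psi)$ of $r\times r$ matrices over $\mathcal O$ with $\Phi\Psi=\Psi\Phi=W\cdot1$. It is *reduced* if all entries lie in $\mathfrak m$.

The $R$-module $N=\operatorname{coker}\Phi$ is maximal Cohen–Macaulay and is locally free on $U$. Every maximal Cohen–Macaulay module without free summands comes from a reduced factorization [Ei]. Define $\gamma_E\in\Gamma(W)$ by $c(\gamma_E)=c_1(N|_U)$.

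The endomorphisms of $E$ form a $2$-periodic complex $\mathcal End(E)$ of free $\mathcal O$-modules, of rank $2r^2$ in each degree. Its cohomology modules have finite length and are
$$H^0(E)\cong\operatorname{Ext}^2_R(N,N),\qquad H^1(E)\cong\operatorname{Ext}^1_R(N,N).$$

Let $\mathfrak a_E$ be the kernel of the map $\mathcal O\to H^0(E)$, $h\mapsto h\cdot\mathrm{id}$. Thus $h\in\mathfrak a_E$ if and only if there are matrices $\Phi',\Psi'$ with
$$\Phi\Psi'+\Phi'\Psi=\Psi\Phi'+\Psi'\Phi=h\cdot1. \tag{3}$$
Differentiating $\Phi\Psi=\Psi\Phi=W\cdot 1$ shows that $J_W\subset\mathfrak a_E$.

We use three theorems.

**Index theorem** [BvS, §1 and Main Theorem]. In an even number of variables, Hochster's theta pairing of two modules is the linking number of their Chern characters. For the pair $(N^*,N)$ in four variables this reads
$$\dim H^0(E)-\dim H^1(E)=\pm L_W(\gamma_E,\gamma_E). \tag{4}$$

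**Extension theorem** [FG, Siu]. Let $X$ be a normal complex space and $A\subset X$ an analytic subset of codimension at least three. The direct image of a locally free sheaf on $X\setminus A$ is a coherent reflexive sheaf on $X$.

**Cohen–Macaulay approximation** [AB]. Every finitely generated $R$-module $M$ fits in an exact sequence $0\to P\to N\to M\to0$, where $N$ is maximal Cohen–Macaulay and $P$ has finite projective dimension.

## 3. From periods to matrix factorizations

For $h$ holomorphic on $B$, let $U_h$ be the first order deformation $\{W+\epsilon h=0\}$ of $U$, where $\epsilon^2=0$.

**Lemma 1.** *Let $\gamma\in\Gamma(W)$.*

(a) *$H^1(U,\mathcal O_U)=0$.*

(b) *If $\gamma$ is of Hodge type, then $c(\gamma)$ is the Chern class of a holomorphic line bundle on $U$.*

(c) *If $c(\gamma)$ is the Chern class of a line bundle on $U_h$, then $\lambda_\gamma(h)=0$.*

*Proof.* We treat two cases together: $\Lambda=\mathbb C$ with $W'=W$, and $\Lambda=\mathbb C[\epsilon]/(\epsilon^2)$ with $W'=W+\epsilon h$. Let $\mathcal O'$ be the structure sheaf of $U$ or $U_h$, respectively. There is an exact sequence
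$$0\to\mathcal O_{B^*}\otimes\Lambda\xrightarrow{\ W'\ }\mathcal O_{B^*}\otimes\Lambda\to\mathcal O'\to0.$$
We have $H^q(B^*,\mathcal O_{B^*})=0$ for $q=1,2$. This gives (a), and it shows that the coboundary
$$H^2(U,\mathcal O')\to H^3(B^*,\mathcal O_{B^*})\otimes\Lambda$$
is injective. Let $\xi$ be the image of $c(\gamma)$ in the last group. By the exponential sequence, $c(\gamma)$ is the Chern class of an invertible $\mathcal O'$-module if and only if $\xi=0$.

The space $H^3(B^*,\mathcal O_{B^*})$ consists of the Laurent series $\sum_{\nu\ge0}a_\nu z^{-\nu-(1,1,1,1)}$ that converge on $(\mathbb C^*)^4$. If a class is represented by a $(0,3)$-form $\alpha$, then $a_\nu$ is a fixed nonzero multiple of $\int_S\alpha\wedge z^\nu dz$ (see [GH, §5.1]). So a class vanishes if all these integrals do.

To compute them for $\xi$, take $\eta$ as in (2) on a tubular neighbourhood $T$ of $U$ in $B^*$. Choose a smooth function $\chi$ on $B^*$ that is supported in $T$ and equals $1$ near $U$. We may assume $\chi|_S=\chi_0\circ W$, with $\chi_0$ supported in a small disc.

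The Dolbeault complex modulo $W'$ is a fine resolution of $\mathcal O'$. In it, $\chi\eta^{0,2}$ represents the image of $c(\gamma)$. Hence $\xi$ is represented by $\bar\partial\chi\wedge\eta^{0,2}/W'$.

For a holomorphic $4$-form $\omega$ and $k\ge1$,
$$
\begin{aligned}
\int_S\frac{\bar\partial\chi\wedge\eta^{0,2}\wedge\omega}{W^k}
&=\int_S\frac{d\chi\wedge\eta\wedge\omega}{W^k}\\
&=\pm\int_{\mathbb C}d\chi_0\wedge I_W(\gamma,\omega)(t)\,\frac{dt}{t^k}\\
&=\pm2\pi i\operatorname*{Res}_{t=0}\frac{I_W(\gamma,\omega)(t)}{t^k}.
\end{aligned}
$$
The first equality holds for reasons of type, the second by Fubini's theorem and (2), and the third by Stokes' theorem.

Since $1/(W+\epsilon h)=1/W-\epsilon h/W^2$, the pairing of $\xi$ with $\omega$ is
$$\pm2\pi i\,\big(I_W(\gamma,\omega)(0)-\epsilon\,I_W(\gamma,h\omega)'(0)\big).$$
The second term is absent when $\Lambda=\mathbb C$. This proves (b) and (c). ∎

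**Theorem C.** *Let $\gamma\in\Gamma(W)$ be nonzero and of Hodge type. There is a reduced matrix factorization $E$ with $\gamma_E=\gamma$ such that*
$$H^1(E)=0,\qquad \dim H^0(E)=|L_W(\gamma,\gamma)|,\qquad \lambda_\gamma(\mathfrak a_E)=0.$$

*Proof.* By Lemma 1(b), $c(\gamma)=c_1(\mathcal L)$ for a line bundle $\mathcal L$ on $U$. Let $j$ be the inclusion of $U$ in $W^{-1}(0)\cap B$. By the extension theorem, $\mathcal M=j_*\mathcal L$ is coherent and reflexive. Its stalk $M$ at $0$ therefore has depth at least two.

We claim that $\operatorname{Ext}^1_R(M,M)=0$. After shrinking $B$, any extension is represented by a sequence of sheaves $0\to\mathcal M\to\mathcal Q\to\mathcal M\to0$. It splits on $U$, because $H^1(U,\mathcal O_U)=0$. A retraction $\mathcal Q|_U\to\mathcal L$ then gives a retraction
$$\mathcal Q\to j_*(\mathcal Q|_U)\to j_*\mathcal L=\mathcal M.$$
This proves the claim.

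Take a Cohen–Macaulay approximation $0\to P\to N\to M\to0$. By the depth lemma, $P$ is zero or has depth three. Having finite projective dimension, it is free. Hence $\det(N|_U)\cong\mathcal L$.

Since $R$ is Gorenstein, $\operatorname{Ext}^i_R(N,P)=0$ for $i>0$. Thus $\operatorname{Ext}^1_R(N,N)\cong\operatorname{Ext}^1_R(N,M)$. This group vanishes, by the exact sequence
$$0=\operatorname{Ext}^1_R(M,M)\to\operatorname{Ext}^1_R(N,M)\to\operatorname{Ext}^1_R(P,M)=0.$$
Remove the free summands of $N$, and let $E=(\Phi,\Psi)$ be the resulting reduced factorization. Then $\gamma_E=\gamma$ and $H^1(E)=0$. Formula (4) gives the dimension of $H^0(E)$.

Finally let $h\in\mathfrak a_E$, and choose $\Phi',\Psi'$ as in (3). Then $(\Phi+\epsilon\Phi',\Psi+\epsilon\Psi')$ factorizes $W+\epsilon h$. So the cokernel of $\Phi+\epsilon\Phi'$ defines a sheaf on $U_h$. It is flat over $\mathbb C[\epsilon]/(\epsilon^2)$ because $\Phi$ is injective, and its reduction is locally free on $U$. It is therefore locally free on $U_h$. Its determinant has Chern class $c(\gamma)$, so $\lambda_\gamma(h)=0$ by Lemma 1(c). ∎

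## 4. Factorizations of size two

The determinant is a nondegenerate quadratic form on $\mathrm{Mat}_2(\mathbb C)\cong\mathbb C^4$. An *isotropic plane* is a two-dimensional linear subspace on which it vanishes. Below, $\operatorname{Res}$ denotes the Grothendieck residue.

**Lemma 2.** *Suppose that $W=\det\Phi$ for a germ $\Phi:(\mathbb C^4,0)\to(\mathrm{Mat}_2(\mathbb C),0)$. Let $E=(\Phi,\operatorname{adj}\Phi)$.*

(a) *The ideal $\mathfrak a_E$ is generated by the four entries of $\Phi$. Moreover $H^0(E)=\mathcal O/\mathfrak a_E$ and $H^1(E)=0$.*

(b) *There is a constant $\kappa\neq0$ such that, for all $\omega$,*
$$I_W(\gamma_E,\omega)(t)=\kappa\operatorname{Res}\begin{bmatrix}\omega\\ \Phi_{11},\Phi_{12},\Phi_{21},\Phi_{22}\end{bmatrix}t+O(t^2).$$

(c) *If $\Pi$ is an isotropic plane and the complex space $D=\Phi^{-1}(\Pi)$ is smooth, then $\gamma_E=\pm[D\cap S]$.*

*Proof.* First let $\Phi$ be the identity map, so that $W=\det$ is an ordinary double point. In this standard case $H^0(E)=\mathbb C$ and $H^1(E)=0$.

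The manifold $U$ is homotopy equivalent to the circle bundle of $\mathcal O(-1,-1)$ over $\mathbb P^1\times\mathbb P^1$. So $H^2(U,\mathbb Z)\cong\mathbb Z$. The class of any isotropic plane is a generator, and so is $c_1(\operatorname{coker}\Phi)$. The monodromy is trivial, so $\gamma_E$ is the vanishing sphere up to sign. Its period for the form $u\,dz$ is $\kappa\,u(0)t+O(t^2)$ with $\kappa\ne0$. This proves the lemma in this case.

In general, the entries of $\Phi$ generate an ideal containing $J_W$. Hence $\Phi$ is finite and flat. The complex $\mathcal End(E)$, the cokernel and the divisor $D$ are pulled back by $\Phi$ from the first case. This gives (a) and (c).

For (b), use (2) with a form $\eta$ pulled back by $\Phi$. By Stokes' theorem we may replace $K_t$ by the preimage of the corresponding manifold for $\det$. So the period of $\omega$ equals the period of its trace $\Phi_*\omega$ in the first case. The trace is a holomorphic form whose coefficient at the origin is the displayed residue [GH, §§5.1–5.2]. ∎

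The next lemma recognizes such factorizations.

**Lemma 3.** *Let $E$ be a reduced matrix factorization with $H^1(E)=0$. Suppose that $H^0(E)\cong\mathcal O/\mathfrak a$ as an $\mathcal O$-module, where $\mathfrak a\subset\mathfrak m$ is generated by a regular sequence of length four. Then, after a change of basis, $E$ has the form in Lemma 2.*

*Proof.* Let $r$ be the size of $E$. Tensor $\mathcal End(E)$ with the Koszul resolution of $\mathbb C=\mathcal O/\mathfrak m$. This resolution is bounded, so we obtain a convergent $2$-periodic spectral sequence
$$\operatorname{Tor}^{\mathcal O}_*(H^*(E),\mathbb C)\ \Longrightarrow\ H^*(\mathcal End(E)\otimes_{\mathcal O}\mathbb C).$$
The left side has total dimension $2^4=16$ per period, by the Koszul resolution of $\mathcal O/\mathfrak a$. The right side has dimension $4r^2$ per period, because the differentials of $\mathcal End(E)$ vanish modulo $\mathfrak m$. Hence $r\le2$.

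We have $r\ne0$ because $H^0(E)\ne0$, and $r\ne1$ because $W$ is irreducible. So $r=2$. In the equation $\det\Phi\cdot\det\Psi=W^2$ neither factor is a unit, so $\det\Phi$ is a unit times $W$. Rescaling a basis vector gives $\det\Phi=W$, and then $\Psi=\operatorname{adj}\Phi$. ∎

## 5. Proof of Theorem A

Write $x=(x_1,x_2)$ and $y=(y_1,y_2)$, and put
$$W_0=f(x)-f(y),\qquad W=f(x)-g(y).$$

**Step 1. The class of the diagonal.** Write $W_0=(x_1-y_1)b_1+(x_2-y_2)b_2$, so that $b_i(x,x)=\partial_if(x)$. Then $W_0$ is the determinant of
$$\begin{pmatrix}x_1-y_1&x_2-y_2\\-b_2&b_1\end{pmatrix}.$$
The entries generate an ideal of colength $\mu$, and the first row cuts out the diagonal $\Delta$. Let
$$\delta=[\Delta\cap S]\in\Gamma(W_0)\subset Ml(f)\otimes Ml(-f).$$
Lemma 2 and formula (4) give $|L_{W_0}(\delta,\delta)|=\mu$. Lemma 2 also gives
$$I_{W_0}\big(\delta,u(x)v(y)\,dx\wedge dy\big)(t)=\kappa\,\langle u,v\rangle\,t+O(t^2), \tag{5}$$
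with $\kappa\ne0$ and
$$\langle u,v\rangle=\operatorname{Res}\begin{bmatrix}u(x)v(x)\,dx\\ \partial_1f,\ \partial_2f\end{bmatrix}.$$
By local duality this pairing is nondegenerate on $\mathbb C\{x\}/J_f$.

We will need that *the tensor $\delta$ has rank $\mu$.* Periods have expansions in terms $t^{\alpha-1}(\log t)^k$, where $\alpha\in\frac1m\mathbb Z_{>0}$ for some $m$. Apply the Laplace transform $\int_0^\infty e^{-t/\zeta}(\cdot)\,dt$ term by term. It takes values in the integral domain $\mathbb C[[\zeta^{1/m}]][\log\zeta]$, and it turns the convolution (1) into a product.

Let $u$ and $v$ run through representatives of a basis of $\mathbb C\{x\}/J_f$. The transforms of the periods (5) form the $\mu\times\mu$ matrix
$$\zeta^2\big(\kappa\langle u,v\rangle+O(\zeta)\big),$$
which has rank $\mu$. By (1), each pure tensor contributes a matrix of rank at most one. So $\delta$ has rank $\mu$.

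**Step 2. The class of $\rho$.** The map $1\otimes\rho:Ml(W_0)\to Ml(W)$ preserves Seifert forms, so it commutes with monodromy. Therefore
$$\gamma:=(1\otimes\rho)\delta\in\Gamma(W),\qquad |L_W(\gamma,\gamma)|=\mu.$$

Since $\rho$ respects Brieskorn lattices, for each $v\in\mathbb C\{y\}$ there is $\tilde v\in\mathbb C\{y\}$ with
$$I_{-g}(\rho(b),v\,dy)=I_{-f}(b,\tilde v\,dy)\qquad\text{for all }b\in Ml(-f).$$
Conversely, every $\tilde v$ corresponds in this way to some $v$. By (1) and (5),
$$I_W\big(\gamma,u(x)v(y)\,dx\wedge dy\big)(t)=\kappa\,\langle u,\tilde v\rangle\,t+O(t^2).$$
Hence $\gamma$ is of Hodge type, and the bilinear form
$$\mathbb C\{x\}\times\mathbb C\{y\}\to\mathbb C,\qquad (u,v)\mapsto\lambda_\gamma(uv), \tag{6}$$
has rank $\mu$.

**Step 3. The endomorphism algebra.** Let $E$ be the factorization of $W$ given by Theorem C. Then
$$\mathcal O/\mathfrak a_E\subset H^0(E),\qquad \dim H^0(E)=\mu.$$
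Since $\lambda_\gamma$ vanishes on the ideal $\mathfrak a_E$, the form (6) factors through the images of $\mathbb C\{x\}$ and $\mathbb C\{y\}$ in $\mathcal O/\mathfrak a_E$. Both images therefore have dimension at least $\mu$. We conclude that $H^0(E)=\mathcal O/\mathfrak a_E$ and that
$$\text{both }\mathbb C\{x\}\text{ and }\mathbb C\{y\}\text{ surject onto }\mathcal O/\mathfrak a_E. \tag{7}$$

In particular, $y_i-p_i(x)\in\mathfrak a_E$ for some $p_1,p_2\in\mathbb C\{x\}$ vanishing at $0$. As $J_W\subset\mathfrak a_E$,
$$\big(y_1-p_1(x),\ y_2-p_2(x),\ \partial_1f,\ \partial_2f\big)\subset\mathfrak a_E.$$
Both ideals have colength $\mu$, so they are equal, and the four generators form a regular sequence.

By Lemma 3 we may assume that $E=(\Phi,\operatorname{adj}\Phi)$, where $\Phi$ is a $2\times2$ matrix with $\det\Phi=W$. By Lemma 2(a), its entries generate $\mathfrak a_E$.

**Step 4. The graph.** By (7),
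$$\mathfrak a_E+(x_1,x_2)=\mathfrak m=\mathfrak a_E+(y_1,y_2).$$
This says that the differential $d_0\Phi$ is injective on each of the planes $\mathbb C^2\times0$ and $0\times\mathbb C^2$. Let $P_x,P_y\subset\mathrm{Mat}_2(\mathbb C)$ be their images.

The quadratic part of $W$ is $\det\circ\,d_0\Phi$, and it has no terms $x_iy_j$. So $P_x$ and $P_y$ are orthogonal for the form $\det$. By dimension, $P_y=P_x^\perp$.

There is an isotropic plane $\Pi$ with $\Pi\cap P_x=0$. To see this, consider the line $\mathbb P(P_x)$ and the smooth quadric $\{\det=0\}$ in $\mathbb P^3$. If the line meets the quadric in at most two points, a general line of either ruling misses it. If it lies on the quadric, any other line of the same ruling misses it.

Since $\Pi=\Pi^\perp$, we also have
$$\Pi\cap P_y=(\Pi+P_x)^\perp=0.$$
Thus $D=\Phi^{-1}(\Pi)$ is defined by two equations whose Jacobian matrices with respect to $x$ and with respect to $y$ are both invertible at $0$. By the implicit function theorem, $D$ is the graph $\{y=\varphi(x)\}$ of a biholomorphic germ $\varphi$. The function $W=\det\Phi$ vanishes on $D$, so
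$$f=g\circ\varphi.$$

**Step 5. The marking.** The map $\mathrm{id}\times\varphi$ carries $W_0$ to $W$ and $\Delta$ to $D$. By Lemma 2(c),
$$(1\otimes\rho)\delta=\gamma_E=\pm[D\cap S]=\pm(1\otimes\varphi_*)\delta.$$
Since $\delta$ has rank $\mu$, it follows that $\rho=\pm\varphi_*$. This proves Theorem A. ∎

**Proof of the Corollary.** The corank is constant in a $\mu$-constant family. Indeed, near a member of corank $c>0$, the splitting lemma with parameters gives a $\mu$-constant family in $c$ variables with one member of multiplicity at least three. Multiplicity is constant in $\mu$-constant families [FP], so the nearby members also have corank $c$.

So every member of the class is right equivalent to $f(x_1,x_2)+q$, where $q=x_3^2+\dots+x_n^2$. For $n>2$, the join identifies $Ml(f)$ with $Ml(f+q)$, and convolution with $t^{n/2-2}$ maps $H''_f$ bijectively onto $H''_{f+q}$ (see [SS, §8] and [GaH2, §7]). Hence isomorphisms $\mathcal B(f+q)\to\mathcal B(g+q)$ are the same as isomorphisms $\mathcal B(f)\to\mathcal B(g)$. The conclusion of Theorem A therefore holds for any two members of the class.

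If marked singularities $(f_1,\pm\rho_1)$ and $(f_2,\pm\rho_2)$ have the same image in $D_{BL}$, then $\rho_2^{-1}\rho_1$ is an isomorphism $\mathcal B(f_1)\to\mathcal B(f_2)$. It equals $\pm\varphi_*$ for a right equivalence $\varphi$. So $BL$ is injective. Passing to the quotient by $G_{\mathbb Z}$ shows that $LBL$ is injective. ∎

## 6. Proof of Theorem B

We use the following known facts. Let $V^\bullet$ denote the filtration by order of growth at $t=0$.

1. Steenbrink's mixed Hodge structure on $H(f)=Ml(f)^\vee$ is determined by $\mathcal B(f)$. Given the monodromy, its Hodge filtration and $\operatorname{Gr}_VH''_f$ determine each other. Its weight graded pieces carry rational polarizations constructed from $L_f$ alone. See [SS], [He99] and [HS, §2].

2. For an algebraic family of singularities over an irreducible variety, these mixed Hodge structures form an admissible variation on a smooth dense Zariski open subset. This follows from the theory of mixed Hodge modules [Sa90].

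3. Consider an admissible, graded-polarized, integral variation on a smooth quasi-projective variety. Its integral Hodge classes whose weight zero graded parts have bounded norm form an algebraic variety, finite over the base. For the weight zero graded variation this is [CDK]. By [BPS, §3], the classes that lift form a closed algebraic subset, and the lift is unique.

Let $Y$ be the quasi-affine variety of polynomials of degree at most $\mu+1$ having a singularity of Milnor number $\mu$ at $0$. By finite determinacy, $Y$ meets every right equivalence class with this Milnor number. The Milnor lattices and Seifert forms form a local system on $Y$ [He11, §§2–3].

Consider the covering space of $Y$ consisting of pairs $(g,\rho)$, where $\rho:Ml(f)\to Ml(g)$ is an isometry of Seifert forms. Let $Z$ be the subset where $\rho^*$ is an isomorphism of mixed Hodge structures. Let $Z'$ be the subset where $\rho^*H''_g=H''_f$. By fact 1, $Z'\subset Z$.

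**Step 1. The set $Z$ is a finite union of algebraic varieties.** By fact 2 and Noetherian induction, $Y$ has a finite partition into smooth subvarieties on which $H(g)$ is an admissible variation. On each of them, a point of $Z$ gives an integral Hodge class
$$\rho^*\in\operatorname{Hom}(H(g),H(f)).$$
By fact 1, $\rho^*$ induces an isometry $r_k$ on the graded piece of each weight $k$. So the norm of its weight zero graded part is
$$\sum_k\operatorname{tr}(r_k^\dagger r_k)=\mu,$$
where $\dagger$ denotes the adjoint for the polarizations.

By fact 3, the integral Hodge classes with this norm form an algebraic variety. On it, being an isometry of Seifert forms is an open and closed condition. This proves the claim.

**Step 2. The set $Z'$ is constructible in each of these varieties.** Let $T$ be a smooth irreducible locally closed subvariety of one of them, with points $s=(g_s,\rho_s)$. By Noetherian induction, it suffices to show that $Z'\cap T$ is Zariski closed after $T$ is replaced by a dense open subset.

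For $a\in Ml(f)$ and a monomial $n$-form $\omega$, expand
$$I_{g_s}(\rho_s(a),\omega)(t)=\sum_{\alpha,k}c_{\alpha,k}(s)\,t^\alpha(\log t)^k.$$
We claim that, after one shrinking of $T$, all the $c_{\alpha,k}$ are regular functions.

The affine hypersurfaces $\{g_s=t\}$ have an algebraic Gauss–Manin connection with regular singularities on a dense Zariski open subset of $T\times\mathbb C^*$ [De]. Shrink $T$ so that this subset contains a punctured neighbourhood of $T\times\{0\}$. The quotients $V^\alpha/V^\beta$ of the Deligne lattices along $t=0$ are then algebraic vector bundles on $T$ with regular connections.

The class of $\omega/dg_s$ gives an algebraic section of such a quotient. The function $c_{\alpha,k}$ is the pairing of this section with a flat section of the dual bundle. That flat section is single-valued on $T$, because $\rho_s(a)$ is. A single-valued flat section of a regular connection is algebraic [De]. This proves the claim.

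The lattice $H''_f$ contains $V^\beta$ for large $\beta$, and monomial forms span $H''_{g_s}$ modulo $V^\beta$. So the inclusion $\rho_s^*H''_{g_s}\subset H''_f$ is a system of linear equations, with constant coefficients, in the functions $c_{\alpha,k}$. It is therefore a Zariski closed condition. On $Z$ the two lattices have the same $\operatorname{Gr}_V$, by fact 1, so inclusion implies equality. Thus $Z'\cap T$ is closed.

**Step 3. Conclusion.** By Steps 1 and 2, $Z'$ is a finite union of smooth connected varieties. Each carries a $\mu$-constant family of marked singularities whose image in $D_{BL}$ is a single point. Since $BL$ is an immersion [He02, Theorem 12.8], its fibres are discrete. So each family maps to a single point of its moduli space $M_\mu^{mar}$.

Hence, up to right equivalence, there are only finitely many pairs $(g,\pm\rho)$ with $\rho:\mathcal B(f)\to\mathcal B(g)$ an isomorphism. This proves all assertions of Theorem B. ∎

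## References

- **[AB]** M. Auslander, R.-O. Buchweitz, *The homological theory of maximal Cohen–Macaulay approximations*, Mém. Soc. Math. France 38 (1989).
- **[AGV]** V. I. Arnold, S. M. Gusein-Zade, A. N. Varchenko, *Singularities of differentiable maps II*, Birkhäuser, 1988.
- **[BPS]** P. Brosnan, G. Pearlstein, C. Schnell, *The locus of Hodge classes in an admissible variation of mixed Hodge structure*, C. R. Math. 348 (2010); arXiv:1002.4422.
- **[BvS]** R.-O. Buchweitz, D. van Straten, *An index theorem for modules on a hypersurface singularity*, Mosc. Math. J. 12 (2012); arXiv:1103.5574.
- **[CDK]** E. Cattani, P. Deligne, A. Kaplan, *On the locus of Hodge classes*, J. Amer. Math. Soc. 8 (1995).
- **[Dao]** H. Dao, *Picard groups of punctured spectra of dimension three local hypersurfaces are torsion-free*, Compos. Math. 148 (2012).
- **[De]** P. Deligne, *Équations différentielles à points singuliers réguliers*, Lecture Notes in Math. 163, 1970.
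- **[DM]** P. Du Bois, F. Michel, *The integral Seifert form does not determine the topology of plane curve germs*, J. Algebraic Geom. 3 (1994).
- **[Ei]** D. Eisenbud, *Homological algebra on a complete intersection, with an application to group representations*, Trans. Amer. Math. Soc. 260 (1980).
- **[FG]** J. Frisch, J. Guenot, *Prolongement de faisceaux analytiques cohérents*, Invent. Math. 7 (1969).
- **[FP]** J. Fernández de Bobadilla, T. Pełka, *Symplectic monodromy at radius zero and equimultiplicity of μ-constant families*, Ann. of Math. 200 (2024).
- **[GaH1]** F. Gauss, C. Hertling, *μ-constant monodromy groups and Torelli results for marked singularities, for the unimodal and some bimodal singularities*, arXiv:1511.08660.
- **[GaH2]** F. Gauss, C. Hertling, *μ-constant monodromy groups and Torelli results for the quadrangle singularities and the bimodal series*, arXiv:1710.03507.
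- **[GH]** P. Griffiths, J. Harris, *Principles of algebraic geometry*, Wiley, 1978.
- **[He93]** C. Hertling, *Analytische Invarianten bei den unimodularen und bimodularen Hyperflächensingularitäten*, Bonner Math. Schriften 250, 1993.
- **[He99]** C. Hertling, *Classifying spaces for polarized mixed Hodge structures and for Brieskorn lattices*, Compositio Math. 116 (1999).
- **[He02]** C. Hertling, *Frobenius manifolds and moduli spaces for singularities*, Cambridge Univ. Press, 2002.
- **[He11]** C. Hertling, *μ-constant monodromy groups and marked singularities*, Ann. Inst. Fourier 61 (2011); arXiv:1108.0546.
- **[HS]** C. Hertling, C. Sevenheck, *Curvature of classifying spaces for Brieskorn lattices*, J. Geom. Phys. 58 (2008).
- **[Mu]** D. Mumford, *The topology of normal singularities of an algebraic surface and a criterion for simplicity*, Publ. Math. IHÉS 9 (1961).
- **[Sa90]** M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
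- **[Sa91]** M. Saito, *Period mapping via Brieskorn modules*, Bull. Soc. Math. France 119 (1991).
- **[Siu]** Y.-T. Siu, *Extending coherent analytic sheaves*, Ann. of Math. 90 (1969).
- **[SS]** J. Scherk, J. H. M. Steenbrink, *On the mixed Hodge structure on the cohomology of the Milnor fibre*, Math. Ann. 271 (1985).
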